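\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}
\newcommand{\HH}{\mathbb H}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\lek}{\preccurlyeq}

\begin{document}
\title{Maxima of the determinant of the Laplacian\\ on moduli spaces of large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.}
Among the metrics of area $4\pi(g-1)$ on a closed surface of genus $g$, the determinant of the Laplacian is maximized by a hyperbolic metric. We study these extremal surfaces as $g\to\infty$. We prove that each of them has systole at least $\log g-C\log\log g$, and that its heat kernel on the diagonal agrees with that of the hyperbolic plane up to $(\log g)^C/g$, at all points and all times. We also determine the maximum within a factor of two: after division by an explicit exponential in $g$, it lies between $(e^{\gamma_E}-o(1))\log g$ and $(2e^{\gamma_E}+o(1))\log g$. The main tool is a half-twist along a long simple closed geodesic, which destroys prescribed closed geodesics and creates almost no others.

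\section{Introduction}

\subsection{General part}

Osgood, Phillips and Sarnak \cite{OPS} proved that, in a conformal class of metrics of fixed area on a closed surface, the zeta-regularized determinant of the Laplacian is largest for the metric of constant curvature. For $g\ge2$ the determinant of the hyperbolic metric tends to zero at the boundary of the moduli space $\mathcal M_g$ \cite{Wolpert}, so it attains a maximum. We call a surface where this happens a \emph{maximizer}. It maximizes the determinant among all Riemannian surfaces of genus $g$ and area $4\pi(g-1)$. Sarnak's program \cite{Sarnak97} asks what these distinguished surfaces are, and what the determinant says about moduli space.

This program is a stated motivation for the work of Hillairet, Kalvin and Kokotov \cite{HKK}, which is our starting point. They compute the determinant of the flat metrics $|df|^2$ on Hurwitz spaces, after cutting the surface along circles and regluing it. Here we turn to the extremal problem itself. We also compare determinants by cutting and regluing, but we do not use their explicit formula.

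In genus one the maximizer is the hexagonal torus \cite{OPS}, which also has the largest systole. In genus two there are numerical studies \cite{KKK,SU}, and Kalvin \cite{Kalvin} has evaluated the determinants of the Bolza surface and the Klein quartic. In large genus, Naud \cite{Naud}, He and Wu \cite{HeWu}, and Gross, Lachman and Nachmias \cite{GLN} found the leading term of $\log\det\Delta$, which is linear in $g$, for random surfaces and for convergent sequences of surfaces. That term does not distinguish a maximizer from a typical surface, and a typical surface has bounded systole \cite{Mirzakhani}. We know of no earlier result on the shape of the maximizers in large genus.

\subsection{Results and organization of the paper}

Write a closed hyperbolic surface of genus $g$ as $X=\Gamma\backslash\HH$. Let $\sys X$ be the length of its shortest closed geodesic and $\lambda_1$ its first positive eigenvalue.

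\begin{thm}\label{T1}
There are absolute constants $c,C>0$ such that, for all large $g$, every maximizer $X$ of genus $g$ has the following properties.
\begin{enumerate}
\item[(i)] $\sys X\ge \log g-C\log\log g$.
\item[(ii)] For all $x\in\HH$ and $r\ge0$,
$$\#\{\gamma\in\Gamma\setminus\{1\}:\ d(x,\gamma x)\le r\}\le (\log g)^C\,\frac{e^r}{g}.$$
\item[(iii)] $\lambda_1\ge c/\log g$.
\end{enumerate}
\end{thm}

Every surface has $\sys X\le2\log(4g-2)$, so (i) says that maximizing the determinant forces the systole to be within a factor $2+o(1)$ of the largest possible. Surfaces with systole $(1-o(1))\log g$ were constructed by Petri and Walker \cite{PW} in a sequence of genera, and by Cai \cite{Cai} in every large genus. The bound (ii) is optimal up to the logarithmic factor, because the left side is asymptotic to $e^r/(4g-4)$ as $r\to\infty$. It is a pointwise counting property of the kind introduced by Sarnak and Xue \cite{SX} for congruence subgroups.

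To state the size of the maximum, put
$$z(X)=\det\Delta_X\cdot e^{-c_0(g-1)},\qquad c_0=4\zeta'(-1)-\tfrac12+\log2\pi .$$
By \cite{DP,Sarnak87}, $z(X)$ is the derivative at $1$ of the Selberg zeta function of $X$. Let $\gamma_E$ be Euler's constant.

\begin{thm}\label{T2}
As $g\to\infty$,
$$(e^{\gamma_E}-o(1))\log g\ \le\ \max_{X\in\mathcal M_g}z(X)\ \le\ (2e^{\gamma_E}+o(1))\log g .$$
\end{thm}

The same factor of two separates Littlewood's bounds for the extreme values of $L(1,\chi)$ \cite{Littlewood}. Our upper bound follows the pattern of his argument, and of McKay's bound for spanning trees in regular graphs \cite{McKay}. We do not determine the exact constant, and we do not address uniqueness of the maximizer.

Let us sketch the proof. Up to terms that can be controlled, $-\log z(X)$ is the sum of $e^{-\ell}$ over the lengths $\ell$ of the closed geodesics that are not too long. Given a short closed geodesic, we find a simple closed geodesic $\alpha$ which crosses it and which, along most of its length, is placed at random in $X$. We cut along $\alpha$ and reglue with a half-turn. After this, each point of $\alpha$ has a random-looking neighbourhood on at least one side. The geodesics that crossed $\alpha$ have disappeared, and the new ones have total weight at most $(\log g)^C/g$. On a maximizer, the old ones therefore cannot have had larger weight. The idea of removing short cycles by reconnecting distant places goes back to the work of Erd\H{o}s and Sachs \cite{ES} on graphs, and was brought to surfaces in \cite{PW}.

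Section 2 expresses $z(X)$ through closed geodesics and collects counting estimates. Section 3 contains the twist. In Section 4 we iterate it, starting from a random surface, to get the lower bound in Theorem \ref{T2}. In Section 5 we prove Theorem \ref{T1} and the upper bound, and finish with two consequences.

Throughout, $g$ is large, and
$$\Lambda=\log g,\qquad t=\Lambda^3,\qquad K=\Lambda^5,\qquad T=\Lambda^6,\qquad V=4\pi(g-1).$$
We write $F\lek G$ if $F\le\Lambda^CG$ with an absolute constant $C$.

\section{The determinant as a sum over closed geodesics}

\subsection{The heat trace}

Closed geodesics $\eta$ are oriented and need not be primitive. We write $\ell=\ell(\eta)$ for the length and $\ell_0$ for the length of the underlying primitive geodesic. To \emph{cross} means to intersect transversally.

The heat kernel $p_s(\rho)$ of $\HH$ decreases with the distance $\rho$, and by \cite{DM}
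\begin{equation}\label{DM}
p_s(\rho)\asymp s^{-1}(1+\rho)(1+\rho+s)^{-1/2}e^{-s/4-\rho/2-\rho^2/4s}.
\end{equation}
The heat kernel of $X$ is $p^X_s(x,y)=\sum_\gamma p_s(d(x,\gamma y))$. The Selberg trace formula \cite[Ch.~9]{Buser} gives $\Theta(s):=\Tr e^{-s\Delta}=Vp_s(0)+S(s)$, where
\begin{equation}\label{S}
S(s)=\int_X\sum_{\gamma\ne1}p_s(d(x,\gamma x))\,dx=\sum_\eta\frac{\ell_0}{e^\ell-1}\,\frac{e^{-(\ell-s)^2/4s}}{\sqrt{4\pi s}} .
\end{equation}
Consequently
\begin{equation}\label{H}
H(u):=\int_0^uS(s)\frac{ds}s=\sum_\eta\frac{\ell_0}{\ell}\,\frac{P_u(\ell)}{e^\ell-1},\qquad
P_u(\ell)=\int_0^u\frac{\ell\,e^{-(\ell-s)^2/4s}}{\sqrt{4\pi s^3}}\,ds .
\end{equation}
Here $P_u(\ell)$ is the probability that $s+\sqrt2B_s$ reaches $\ell$ by time $u$, where $B$ is a standard Brownian motion. So it decreases with $\ell$. Moreover $P_u(\ell)\le e^{-(\ell-u)^2/4u}$ for $\ell\ge u$, and $1-P_u(\ell)\le e^{-(\ell-u)^2/4u}$ for $\ell\le u$. It follows that
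\begin{equation}\label{P}
\int_L^\infty P_u(\ell)\frac{d\ell}\ell=\log\frac uL+o(1)\qquad(L\to\infty,\ u\ge2L).
\end{equation}

\begin{lemma}\label{L1}
Put $R(u)=\int_u^\infty(\Theta(s)-1)\,ds/s\ge0$. For every $u>0$,
\begin{equation}\label{z}
\log z(X)=\gamma_E+\log u-H(u)-R(u)+V\int_u^\infty p_s(0)\frac{ds}s .
\end{equation}
The last term is $o(1)$ if $u\ge4\Lambda$. If $\Theta(u)\le\frac32$, then $R(u)\le2(\Theta(u)-1)$.
\end{lemma}

\begin{proof}
The spectral zeta function is $\Gamma(w)^{-1}\int_0^\infty s^{w-1}(\Theta(s)-1)\,ds$. The term $Vp_s(0)$, integrated over $(0,\infty)$, contributes $c_0(g-1)$ to $\log\det\Delta$ \cite{DP,Sarnak87}. The constant $-1$, integrated over $(0,u)$, contributes $-u^w/\Gamma(1+w)$ to the zeta function, hence $\gamma_E+\log u$ to $\log\det\Delta$. The rest contributes $-H(u)-\int_u^\infty(S(s)-1)\,ds/s$. This is \eqref{z}.

The second claim follows from \eqref{DM}. If $\Theta(u)\le\frac32$, then $e^{-u\lambda_j}\le\frac12$ for all $j\ge1$. Hence $\Theta(yu)-1\le2^{1-y}(\Theta(u)-1)$ for $y\ge1$, which gives the third claim.
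\end{proof}

\subsection{Admissible surfaces}

Put $n(x,y,r)=\#\{\gamma\in\Gamma: d(x,\gamma y)\le r\}$, and suppose that $\sys X\ge1/\Lambda$. Comparing areas gives
\begin{equation}\label{C1}
n(x,y,r)\lek e^r .
\end{equation}
The surface has a $1$-net with $\lek g$ points, so it has $\lek ge^r$ closed geodesics of length at most $r$. Also $(\ell-s)^2/4s\ge\ell/3$ when $\ell\ge3s$. Therefore, for $u\ge4\Lambda$,
\begin{equation}\label{tail}
\text{the terms with $\ell>3u$ contribute $O(g^{-2})$ to $H(u)$, and to $S(s)$ for $1\le s\le u$.}
\end{equation}

\begin{definition}
$X$ is \emph{admissible} if $\sys X\ge1/\Lambda$, $\Theta(t)\le\frac32$, and $S(s)\le\Lambda^3$ for $1\le s\le t$.
\end{definition}

An admissible surface has $\lambda_1\ge(\log2)/t$. Since $S\le\Theta$, it has $S(s)\le\Lambda^3$ for all $s\ge1$.

\begin{lemma}\label{L2}
Let $X$ be admissible. Then $\diam X\le3K$, and
\begin{equation}\label{C3}
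\int_X\bigl(n(x,x,r)-1\bigr)\,dx\lek e^r\qquad(0\le r\le2T).
\end{equation}
If $2+3\Lambda/\lambda_1\le r_0\le K$, then for all $x,y$
\begin{equation}\label{C2}
n(x,y,r)\lek e^r/g\qquad(r\ge r_0).
\end{equation}
In particular \eqref{C2} holds with $r_0=K$.
\end{lemma}

\begin{proof}
By \eqref{DM}, $p_r(\rho)\ge cr^{-1/2}e^{-r}$ for $\rho\le r$ and $r\ge1$. Together with \eqref{S} and $S(r)\le\Lambda^3$, this gives \eqref{C3}.

By \eqref{DM} and \eqref{C1} we have $p_1^X\lek1$. The eigenfunction expansion then gives
$$|p^X_{r_0}(x,y)-1/V|\le e^{-(r_0-1)\lambda_1}\sup p_1^X\le1/(2V).$$
The upper bound on $p^X_{r_0}$ proves \eqref{C2} for $r=r_0$. Let $r>r_0$. If $d(x,y')\le r$, then $B(x,r-r_0+2)\cap B(y',r_0)$ contains a disc of radius $1$. Hence
$$n(x,y,r)\le C\int_{B(x,r-r_0+2)}n(w,y,r_0)\,dw\lek e^r/g.$$
Finally, if two points of $X$ were more than $3K$ apart, \eqref{DM} and \eqref{C1} would give $p^X_K\lek e^{-K}$ at these points. This contradicts $p^X_K\ge1/(2V)$.
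\end{proof}

\section{Twisting along a long simple closed geodesic}

This section is devoted to the following statement.

\begin{proposition}\label{twist}
Let $X$ be admissible and let $\beta$ be a simple closed geodesic of length at most $14K$. There are simple closed geodesics $\alpha_1,\alpha_2$ with the following properties.
\begin{enumerate}
\item[(a)] Every closed geodesic of length at most $K$ which crosses $\beta$ crosses $\alpha_1$ or $\alpha_2$.
\item[(b)] Let $X_i$ be obtained by cutting $X$ along $\alpha_i$ and regluing with a shift by half the length of $\alpha_i$. The closed geodesics of $X_i$ which cross $\alpha_i$ and have length at most $K$ satisfy $\sum e^{-\ell}\lek1/g$.
\end{enumerate}
\end{proposition}

\subsection{Choice of a geodesic segment}

Put $k(x,y)=e^{-d(x,y)}$ if $d(x,y)\le2K$, and $k(x,y)=0$ otherwise. Let $y$ run over the circle of radius $r$ about $x$, and let $d(x,w)=\rho$. In polar coordinates $\cosh d(y,w)=\cosh r\cosh\rho-\sinh r\sinh\rho\cos\theta$. So the mean of $1/\cosh d(y,w)$ equals $(\cosh(r-\rho)\cosh(r+\rho))^{-1/2}$. It follows that
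\begin{equation}\label{mean}
\text{the mean of $k(y,w)$ is at most $2e^{-\max(r,\rho)}$, and it vanishes if $\rho>r+2K$.}
\end{equation}

Choose a unit tangent vector of $X$ at random with respect to Liouville measure. Let $\sigma:[0,T]\to\HH$ be a lift of the geodesic segment that it determines. Let $\delta_-$ and $\delta_+$ be the shortest paths in $X$ from $\beta$ to $\sigma(0)$ and to $\sigma(T)$. They are almost surely unique and have length at most $3K$. With $k_X(x,w)=\sum_\gamma k(x,\gamma w)$, define
\begin{align*}
I_0&=\int_0^T\!\!\int_0^T\sum_{\gamma\ne1}k(\sigma(s),\gamma\sigma(s'))\,ds'\,ds,&
I_\beta&=\int_0^T\!\!\int_\beta k_X(\sigma(s),w)\,dw\,ds,\\
I_+&=\int_0^{T-K}\!\!\int_{\delta_+}k_X(\sigma(s),w)\,dw\,ds,&
I_-&=\int_K^{T}\!\!\int_{\delta_-}k_X(\sigma(s),w)\,dw\,ds .
\end{align*}

\begin{lemma}\label{L3}
One can choose $\sigma$ so that $I_0+I_\beta+I_++I_-\lek1/g$.
\end{lemma}

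\begin{proof}
We bound the expectations. Each point $\sigma(s')$ is uniformly distributed on $X$. Given this point, $\sigma(s)$ is uniform on the circle of radius $|s-s'|$ about it. By \eqref{mean} and \eqref{C3}, the integrand of $I_0$ has expectation at most
$$\frac2V\int_X\sum_{\gamma\ne1,\ d(x,\gamma x)\le2T}e^{-d(x,\gamma x)}\,dx\lek\frac1g .$$
The integrand of $I_\beta$ has expectation $V^{-1}\int_\HH k(x,w)\,dx\lek1/g$.

For $I_+$ we condition on the point $x=\sigma(T)$, which determines $\delta_+$. Put $r=T-s\ge K$. By \eqref{mean} and \eqref{C2}, for every $w$ the conditional expectation of $k_X(\sigma(s),w)$ is at most
$$\sum_{d(x,\gamma w)\le r+2K}2e^{-\max(r,\,d(x,\gamma w))}\lek\frac1g .$$
The case of $I_-$ is symmetric. All the domains of integration have measure $\lek1$.
\end{proof}

Fix such a $\sigma$. Since $I_0$ and $I_\beta$ are $o(1)$, we have
\begin{equation}\label{apart}
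d(\sigma,\gamma\sigma)\ge1\quad\text{for all }\gamma\ne1,
\end{equation}
and in $X$ the segment $\sigma$ is at distance at least $1$ from $\beta$. Thus $\sigma$ is simple in $X$, and $\delta_\pm$ have length at least $1$. Since $I_\pm=o(1)$, the path $\delta_+$ misses $\sigma[0,T-K]$ and $\delta_-$ misses $\sigma[K,T]$. In particular neither path contains the endpoint of the other on $\sigma$. Being shortest paths to $\beta$, they are therefore disjoint outside $\beta$. After an arbitrarily small perturbation we may assume that they start at different points of $\beta$.

\subsection{Closing the segment}

Follow $\delta_\pm$ from $\beta$ until they first meet $\sigma$, at points $\sigma(s_\pm)$. Then $s_-\le K$ and $s_+\ge T-K$. Together with $\sigma[s_-,s_+]$, these two paths form a simple arc $\omega$ which meets $\beta$ only at its ends. Closing $\omega$ by either of the two arcs of $\beta$ gives simple closed curves $c_1,c_2$.

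Let $c$ be one of them. It consists of $\sigma[s_-,s_+]$ and a path of length at most $20K$. Let $\tilde c$ be its lift through $\sigma$, and let $a\in\Gamma$ be the translation by one period of $\tilde c$. Then $d(\sigma(s_+),a\sigma(s_-))\le20K$, so $a\ne1$. Hence $c$ is homotopic to a simple closed geodesic $\alpha$, whose lift $\tilde\alpha$ is the axis of $a$. These are the geodesics $\alpha_1,\alpha_2$ of the Proposition.

\begin{lemma}\label{L4}
We have $T-48K\le\ell(\alpha)\le T+20K$. There is an arc $J\subset\tilde\alpha$ of length at least $T-48K$, which embeds in $\alpha$, such that for all $x\in J$
\begin{equation}\label{clean}
\sum_{\alpha'}e^{-d(x,\alpha')}\lek1/g .
\end{equation}
The sum is over the lifts $\alpha'\ne\tilde\alpha$ of $\alpha$ with $d(x,\alpha')\le K+2$.
\end{lemma}

\begin{proof}
Let $\pi:\HH\to\mathbb R$ be the orthogonal projection to the line containing $\sigma$, with $\pi(\sigma(s))=s$. We use three standard facts.
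\begin{itemize}
\item The function $\pi$ is $1$-Lipschitz and is monotone along geodesics.
\item A geodesic segment which stays at distance at least $1$ from the line has a projection of bounded length.
\item A geodesic whose projection contains $[s-K,s+K]$ passes within $o(1)$ of $\sigma(s)$.
\end{itemize}
We have $\pi(a\sigma(s_-))\ge T-21K$. By \eqref{apart} and the second fact, no part of $a\sigma$ projects onto $[T-22K,T-21K]$. So $\pi\ge T-22K$ on $a\sigma$. In the same way $\pi\le22K$ on $a^{-1}\sigma$.

Let $m=\sigma(T/2)$, and suppose $\pi(y)\ge T/2$. The segment from $a^{-1}m$ to $y$ passes within $1$ of $\sigma(T/4)$. Hence the segment from $m$ to $ay$ passes within $1$ of $a\sigma$, and monotonicity gives $\pi(ay)\ge T-23K$. So the attracting fixed point of $a$ lies in the closure of $\{\pi\ge T-23K\}$. Similarly the repelling one lies in the closure of $\{\pi\le23K\}$.

Let $J$ be the arc of $\tilde\alpha$ projecting onto $[24K,T-24K]$. It lies within $o(1)$ of $\sigma$. By \eqref{apart} it is disjoint from its translates, so it embeds in $\alpha$. Since also $\ell(\alpha)\le\ell(c)$, the length bounds follow.

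A geodesic segment in $\HH$ lies within $C\log(2+l)$ of any path of length $l$ with the same ends \cite[III.H.1.6]{BH}. Apply this to one period of $\tilde\alpha$, starting near $m$. It shows that $\tilde\alpha$ lies within distance $\rho=O(\log\Lambda)$ of $\tilde c$.

Now let $x\in J$, and let $E\subset[K,T-K]$ be a unit interval such that $\sigma(E)$ lies within distance $2$ of $x$. If $\alpha'=\gamma\tilde\alpha$ occurs in \eqref{clean}, then $\gamma\tilde c$ has a piece of unit length within $d(x,\alpha')+\rho+1$ of $x$. Thus
$$e^{-d(x,\alpha')}\le e^{\rho+3}\int_E\int_{\gamma\tilde c}k(\sigma(s),w)\,dw\,ds .$$
For different $\alpha'$, the curves $\gamma\tilde c$ are made of different translates of the pieces of $c$. These pieces lie in $\sigma$, $\delta_\pm$ and $\beta$, and the segment $\sigma$ itself does not occur. So the sum in \eqref{clean} is at most $e^{\rho+3}(I_0+I_\beta+I_++I_-)\lek1/g$.
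\end{proof}

\subsection{Proof of Proposition \ref{twist}}

(a) Let $\eta$ have length at most $K$ and cross $\beta$. Suppose that it crosses neither $\alpha_1$ nor $\alpha_2$. It is too short to be an iterate of either, so it is disjoint from both.

If $\omega$ arrives at $\beta$ from opposite sides, a neighbourhood of $\beta\cup\omega$ is a one-holed torus. Its geodesic realization contains $\beta$, and contains $\alpha_1,\alpha_2$ as curves meeting once. The complement of $\alpha_1\cup\alpha_2$ in it is an annulus along the boundary. So $\eta$ cannot enter the interior of the torus, which is a contradiction.

If $\omega$ arrives from one side, then $\beta,\alpha_1,\alpha_2$ bound a pair of pants, and $\eta$ contains a geodesic arc in it from $\beta$ to $\beta$. The complement of the seam joining $\alpha_1$ to $\alpha_2$ retracts onto $\beta$, so this arc meets the seam. Hence the distance from $\beta$ to the seam is at most $K/2$. The perpendicular from $\beta$ to the seam and its mirror image form a simple arc, which together with an arc of $\beta$ is homotopic to $\alpha_1$. So $\ell(\alpha_1)\le15K$, contrary to Lemma \ref{L4}.

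\medskip
(b) Write $\alpha=\alpha_i$ and $X_i=\Gamma'\backslash\HH$. The components of the complement of the lifts of $\alpha$ are convex, and are isometric to the corresponding components for $X$. The arc $J$ covers more than half of $\alpha$. So, after the shift, every point $x$ of a lift $\tilde\alpha$ comes from a point of $J$ on at least one of its two sides. Call this a good side of $x$. The boundary lines $\alpha'\ne\tilde\alpha$ of the component on the good side satisfy \eqref{clean}. In particular they all lie at distance at least $\Lambda-C\log\Lambda$ from $x$.

Choose a $1$-net of $O(T)$ points on $\alpha$, and fix lifts $x_j\in\tilde\alpha$. Let $\eta$ be a closed geodesic of $X_i$ crossing $\alpha$. Some lift of $\eta$ crosses $\tilde\alpha$ within distance $1$ of some $x_j$. After possibly reversing $\eta$, this lift points into the good side of $x_j$. Let $\gamma\in\Gamma'$ be the translation by $\ell(\eta)$ along it. Then $d(x_j,\gamma x_j)\le\ell(\eta)+2$.

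The line $\gamma\tilde\alpha$ is disjoint from $\tilde\alpha$ and lies on the good side. Hence $\gamma x_j$ lies in the closed half-plane cut off by one of the lines $\alpha'$. This shows first that $\ell(\eta)\ge\Lambda-C\log\Lambda$. The closed geodesics not crossing $\alpha$ have the same length as in $X$, so $\sys X_i\ge1/\Lambda$.

Next, the $1$-neighbourhood of the half-plane cut off by $\alpha'$ subtends an angle $O(e^{-d(x_j,\alpha')})$ at $x_j$. Comparing areas, the half-plane contains $\lek e^{r-d(x_j,\alpha')}$ points of $\Gamma'x_j$ within distance $r$ of $x_j$. Since $\gamma$ determines $\eta$, summation over $r\le K+2$ gives
$$\sum_{\ell(\eta)\le K}e^{-\ell(\eta)}\lek\sum_j\ \sum_{d(x_j,\alpha')\le K+2}e^{-d(x_j,\alpha')}\lek\frac1g .\qquad\qed$$

\subsection{Effect on the heat trace}

Call the closed geodesics of $X_i$ that cross $\alpha_i$ \emph{new}. The others correspond, with the same lengths, to the closed geodesics of $X$ that do not cross $\alpha_i$. Proposition \ref{twist}(b), together with \eqref{S}, \eqref{H} and \eqref{tail} for $u=t$, gives the following.

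\begin{corollary}\label{new}
The new geodesics have length at least $\Lambda-C\log\Lambda$. They contribute $\lek1/g$ to $S(s)$ for $1\le s\le t$, and to $H(u)$ for $u\le t$.
\end{corollary}

The next lemma supplies a curve $\beta$ for removing the shortest geodesic.

\begin{lemma}\label{L5}
On an admissible surface, a shortest closed geodesic $\eta$ is crossed by a simple closed geodesic of length at most $14K$.
\end{lemma}

\begin{proof}
The geodesic $\eta$ is simple and has length $O(\Lambda)$. Cut along it. Every point is within $3K$ of the boundary.

If $\eta$ is nonseparating, the two boundary circles are joined by a simple arc of length at most $6K$. Close this arc along $\eta$ to get a simple closed curve crossing $\eta$ once.

If $\eta$ separates, the maximal embedded half-collar on each side has width at most $3K$. So each side contains a simple essential arc of length at most $6K$ with ends on $\eta$. Join the two arcs across a thin annulus around $\eta$. The resulting simple closed curve crosses $\eta$ twice and forms no bigon with it.

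In both cases, take the geodesic representative.
\end{proof}

\section{Surfaces with large determinant}

In this section we prove the lower bound in Theorem \ref{T2}. We need two known facts about a random surface in $\mathcal M_g$, for the Weil--Petersson probability measure.

First, by Mirzakhani \cite{Mirzakhani}, there is $c_1>0$ such that $\lambda_1\ge c_1$ and $\sys X\ge1/\Lambda$ with probability tending to $1$.

Second, for fixed $D\ge1$ and $\kappa>0$, and for bounded measurable $F$ supported in $[0,D\Lambda]$,
\begin{equation}\label{WP}
\mathbb E\sum_{\eta\ \mathrm{primitive}}F(\ell(\eta))=\int_0^\infty F(\ell)\,\frac{4\sinh^2(\ell/2)}{\ell}\,d\ell+O_{D,\kappa}\Bigl(\frac1g\sup_\ell|F(\ell)|e^{(1+\kappa)\ell}\Bigr).
\end{equation}
This is the leading term of the expansion of Anantharaman and Monk \cite{AM} for the sum over all closed geodesics. It builds on the work of Wu and Xue \cite{WX} and of Lipnowski and Wright \cite{LW}.

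\begin{proposition}\label{lower}
We have $\max_{\mathcal M_g}\log z\ge\gamma_E+\log\Lambda-o(1)$.
\end{proposition}

\begin{proof}
Fix $0<\varepsilon<\frac12$, and put $B=\max(4,2/c_1)$, $u=B\Lambda$ and $L=(1-\varepsilon)\Lambda$. Consider the following sums over primitive geodesics:
$$W=\sum_{\ell\le3u}e^{-\ell},\qquad Y=\sum_{L<\ell\le3u}e^{-\ell}P_u(\ell).$$
Apply \eqref{WP} with $D=3B$ and $\kappa=1/(2D)$, and use \eqref{P}. This gives $\mathbb EW=O(\log\Lambda)$ and $\mathbb EY\le\log(u/L)+o(1)$. By Markov's inequality, $W\le\Lambda$ with probability tending to $1$, and $Y\le(1+\varepsilon)\mathbb EY$ with probability at least $\varepsilon/(1+\varepsilon)$. So there is a surface $X^0$ with
$$\lambda_1\ge c_1,\qquad\sys X^0\ge1/\Lambda,\qquad W\le\Lambda,\qquad Y\le(1+\varepsilon)\log(u/L)+o(1).$$

For $1/\Lambda\le\ell_0\le3u$ we have $\sum_{m\ge1}\ell_0/(e^{m\ell_0}-1)\le C\Lambda e^{-\ell_0}$. Hence \eqref{S} and \eqref{tail} give $S(s)=O(\Lambda^2)$ on $X^0$ for $1\le s\le u$. In particular $\Theta(1)=O(g)$, and
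$$\Theta(u)-1\le e^{-c_1(u-1)}\Theta(1)=o(1).$$
For $s\ge u$ we have $S(s)\le\Theta(u)$. Thus $X^0$ is admissible, and the two inequalities on $S$ and $\Theta$ hold with room to spare.

We now repeat the following step for as long as the systole is at most $L$. Take a shortest closed geodesic, choose $\beta$ by Lemma \ref{L5}, and twist along a curve $\alpha_i$ from Proposition \ref{twist} that crosses this geodesic. By Corollary \ref{new}, all the new geodesics are longer than $L$. So each step decreases the number of primitive geodesics of length at most $L$. On $X^0$ this number is at most $e^LW\le\Lambda g^{1-\varepsilon}$.

The geodesics created in all the steps together therefore contribute $\lek g^{-\varepsilon}$ to $H(u)$, and to $S(s)$ for $1\le s\le t$. By induction every intermediate surface is admissible. So the process can be continued until it reaches a surface $X^*$ with $\sys X^*>L$.

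On $X^*$ we have $\Theta(u)=1+o(1)$, so $R(u)=o(1)$ by Lemma \ref{L1}. The geodesics of $X^*$ inherited from $X^0$ all have $\ell_0>L$. By \eqref{H} and \eqref{tail}, it follows that $H(u)\le(1+o(1))Y+o(1)$. Now \eqref{z} gives
$$\log z(X^*)\ge\gamma_E+\log(B\Lambda)-(1+\varepsilon)\log\frac B{1-\varepsilon}-o(1)=\gamma_E+\log\Lambda-O(\varepsilon)-o(1).$$
Since $\varepsilon$ is arbitrary, the Proposition follows.
\end{proof}

\section{Geometry of the maximizers}

From now on $X$ is a maximizer.

\subsection{First estimates}

Proposition \ref{lower} and \eqref{z} with $u=4\Lambda$ give
$$H(4\Lambda)+R(4\Lambda)\le\log4+o(1)\le2 .$$
The bound on $H$, applied to a single term of \eqref{H}, gives $\sys X\ge c$. The bound on $R$ gives $\int_{4\Lambda}^\infty e^{-s\lambda_1}ds/s\le2$. Hence $\lambda_1\ge c/\Lambda$, which is Theorem \ref{T1}(iii).

For $s\ge1$, each term of \eqref{S} decreases by at most a bounded factor on $[s,s+1]$. So $S(s)\le CsH(s+1)\le C\Lambda$ for $1\le s\le4\Lambda-1$. It follows that $\Theta(4\Lambda-1)\le C\Lambda$, and so $S(s)\le C\Lambda$ for all $s\ge1$. Moreover
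\begin{equation}\label{theta}
\Theta(t)-1\le C\Lambda e^{-c\Lambda^2}\le g^{-2}.
\end{equation}
Thus $X$ is admissible.

\subsection{The systole}

\begin{proposition}\label{cross}
Let $\beta$ be a simple closed geodesic on $X$ of length at most $14K$. The closed geodesics which cross $\beta$ and have length at most $t/2$ satisfy $\sum e^{-\ell}\lek1/g$.
\end{proposition}

\begin{proof}
Let $\alpha_i$ and $X_i$ be as in Proposition \ref{twist}. Let $M_i$ be the contribution to $H_X(t)$ of the geodesics of $X$ that cross $\alpha_i$. By Corollary \ref{new}, \eqref{theta} and Lemma \ref{L1},
$$H_{X_i}(t)\le H_X(t)-M_i+\Lambda^C/g,\qquad\Theta_{X_i}(t)-1\lek1/g,\qquad R_{X_i}(t)\lek1/g .$$
Subtract the formulas \eqref{z} with $u=t$ for the two surfaces, and use $R_X(t)\ge0$. Since $X$ is a maximizer,
$$0\ge\log z(X_i)-\log z(X)\ge M_i-\Lambda^{C}/g .$$
So $M_1+M_2\lek1/g$. By Proposition \ref{twist}(a), each geodesic in the statement is counted in $M_1$ or $M_2$. Its term in \eqref{H} is at least $ct^{-1}e^{-\ell}$, because $\ell_0\ge c$ and $P_t(\ell)\ge\frac12$.
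\end{proof}

Apply this to the curve $\beta$ of Lemma \ref{L5}. We get $e^{-\sys X}\lek1/g$, which is Theorem \ref{T1}(i).

\subsection{Counting lattice points}

To prove (ii) we need curves $\beta$ through every part of the surface.

\begin{lemma}\label{L6}
For every point $y\in X$ and direction $\theta$ at $y$, there is a simple closed geodesic of length $O(\Lambda^2)$ which passes within $o(1)$ of $y$, in the direction $\theta+o(1)$.
\end{lemma}

\begin{proof}
Let $U$ be the open disc of radius $\rho=3\log\Lambda$ about $y$. It is embedded, by (i). Let $y_\pm$ be the ends of its diameter in the direction $\theta$.

Let $v(r)$ be the area of the set of points that can be reached from $y_+$ by a path of length at most $r$ in $X\setminus U$. By (i), for $r=\Lambda/4$ this set contains an embedded half-disc of radius $r$. So $v(\Lambda/4)\ge cg^{1/4}$. Buser's inequality $\lambda_1\le2h+10h^2$ \cite{Buser82} and (iii) show that the Cheeger constant of $X$ satisfies $h\ge c/\Lambda$. For almost every $r\ge\Lambda/4$ with $v(r)\le V/2$, we therefore have
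$$v'(r)\ge hv(r)-\operatorname{length}(\partial U)\ge hv(r)/2 .$$
Hence $v(r)>V/2$ for some $r=O(\Lambda^2)$. The same holds for $y_-$. So $y_+$ and $y_-$ are joined in $X\setminus U$ by a simple path of length $O(\Lambda^2)$. Together with the diameter, this path forms a simple loop at $y$.

Lift the loop starting from $\tilde y$, and let $a\tilde y$ be its endpoint. Outside $B(\tilde y,\rho)$, a path of length $O(\Lambda^2)$ changes its polar angle about $\tilde y$ by $O(\Lambda^2e^{-\rho})=o(1)$. Hence $a\ne1$, and $a\tilde y$ is seen from $\tilde y$ in the direction $\theta+o(1)$. In the same way $a^{-1}\tilde y$ is seen in the direction $\theta+\pi+o(1)$. Since the translation length of $a$ is at least $1$, its axis passes within $o(1)$ of $\tilde y$, in the direction $\theta+o(1)$. The axis projects to the required geodesic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}(ii)]
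For $r\ge t/4$ the claim is \eqref{C2} with $r_0=t/4$, which is allowed by (iii). So let $r<t/4$.

Fix $y\in\HH$ and apply Lemma \ref{L6} to two orthogonal directions at $y$. Every line passing within $1/10$ of $y$ crosses a lift of one of the two resulting geodesics. A closed geodesic of length $\ell$ has $O(\ell)$ lifts passing within $1/10$ of $y$. Write $\ell(\gamma)$ for the translation length of $\gamma$. By Proposition \ref{cross},
\begin{equation}\label{local}
\sum_\gamma e^{-\ell(\gamma)}\lek1/g,
\end{equation}
where the sum is over the $\gamma\ne1$ with $\ell(\gamma)\le t/2$ whose axis passes within $1/10$ of $y$.

Now let $\gamma\ne1$ satisfy $d(x,\gamma x)\le r$, and let $b$ be the distance from $x$ to its axis. We have
$$\sinh\tfrac12d(x,\gamma x)=\cosh b\,\sinh\tfrac12\ell(\gamma),$$
and $\ell(\gamma)\ge1$. Hence $e^{-r}\le Ce^{-\ell(\gamma)-2b}$. Fix a maximal $1/10$-separated subset of $\HH$. The axis passes within $1/10$ of a point $y$ of this set with $d(x,y)\le b+1$. Summing \eqref{local} over $y$, we get
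$$e^{-r}\bigl(n(x,x,r)-1\bigr)\lek\frac1g\sum_ye^{-2d(x,y)}\lek\frac1g .\qedhere$$
\end{proof}

\subsection{The upper bound for the determinant}

Write $\lambda_j=\frac14+r_j^2$ and $\nu_\eta=\ell_0/(2\sinh(\ell/2))$. For a smooth even function $\phi$ with compact support, put $\hat\phi(r)=\int\phi(x)e^{irx}dx$. The Selberg trace formula reads
$$\sum_j\hat\phi(r_j)=(g-1)\int_{\mathbb R}\hat\phi(r)\,r\tanh(\pi r)\,dr+\sum_\eta\nu_\eta\,\phi(\ell).$$
Fix a smooth even $f\ge0$ supported in $[-1,1]$ with $\int f(x)e^{x/2}dx=1$. For $L\ge2$ take $\phi(x)=f(x-L)+f(x+L)$, so that $\hat\phi(r)=2\cos(Lr)\hat f(r)$.

The eigenvalue $0$ contributes at least $e^{L/2}$. The other eigenvalues below $\frac14$ contribute nonnegative amounts. Since $\sys X\ge1$, we have $\Theta(s)\le Cg/s$ for $s\le1$. So there are at most $Cg\lambda$ eigenvalues below $\lambda$ for each $\lambda\ge1$, and the real $r_j$ contribute $O(g)$. The integral term is also $O(g)$. Therefore
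$$\sum_\eta\nu_\eta f(\ell-L)\ge e^{L/2}-Cg .$$

By \eqref{H}, $H(t)=\sum_\eta\nu_\eta e^{-\ell/2}P_t(\ell)/\ell$. Insert $e^{-\ell/2}=\int f(\ell-L)e^{-L/2}dL$, keep only $L\ge2\Lambda$, and use that $P_t(\ell)/\ell$ is decreasing. With \eqref{P} this gives
$$H(t)\ge\int_{2\Lambda}^\infty\bigl(1-Cge^{-L/2}\bigr)\frac{P_t(L+1)}{L+1}\,dL=\log\frac t{2\Lambda}-o(1).$$
Hence $\log z(X)\le\gamma_E+\log(2\Lambda)+o(1)$ by \eqref{z}. Together with Proposition \ref{lower}, this proves Theorem \ref{T2}. \qed

\subsection{Two consequences}

\begin{corollary}
On a maximizer of large genus $g$,
$$0\le p^X_s(x,x)-p_s(0)\le(\log g)^C/g\qquad\text{for all $x\in X$ and all $s>0$.}$$
\end{corollary}

\begin{proof}
By (i) and (ii), $n(x,x,r)-1\lek\operatorname{Area}B(x,r)/g$ for all $r>0$. Integrate this against the positive measure $-\partial_rp_s(r)\,dr$, and use that $p_s$ has total mass $1$ on $\HH$.
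\end{proof}

The difference tends to $1/V$ as $s\to\infty$, so only the logarithmic factor can be improved. The last statement concerns the Hurwitz spaces of \cite{HKK}: those of small degree contain no maximizer.

\begin{corollary}
Every nonconstant meromorphic function on a maximizer of large genus $g$ has degree at least $cg/\log g$.
\end{corollary}

\begin{proof}
A meromorphic function of degree $N$ gives $\lambda_1V\le8\pi N$, by Yang and Yau \cite{YY}. Apply (iii).
\end{proof}

\end{document}
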